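\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-uniqueness for isothermal gas dynamics]{Non-uniqueness of entropy solutions for one-dimensional isothermal gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded initial datum for the one-dimensional isothermal Euler equations, away from vacuum and smooth except at one point, which has infinitely many global solutions satisfying every convex entropy inequality. Each solution starts as a piecewise locally Lipschitz flow with exactly two Lax shocks. The derivative of the datum lies in weak $L^1$, whereas uniqueness is known for data of bounded variation.

The construction also applies, locally in time, to every polytropic pressure law. It rests on a second order instability of the sound waves trapped between two strong shocks.
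\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}

In the Lagrangian mass coordinate, one-dimensional barotropic gas dynamics is governed by
$$
(E)\qquad\left\{\begin{array}{l} v_t-u_x=0,\qquad u_t+p(v)_x=0,\\ (v,u)_{|t=0}=(v_0,u_0).\end{array}\right.
$$
Here $v>0$ is the specific volume, $u$ is the velocity, and $p(v)=v^{-\gamma}/\gamma$. The gas is isothermal if $\gamma=1$ and polytropic if $\gamma>1$. We write $U=(v,u)$ and $U_0=(v_0,u_0)$.

By an \emph{entropy solution} we mean a distributional solution which takes its values in a compact subset of $\{v>0\}$, is continuous in time with values in $L^1_{loc}$, and satisfies
$$
\eta(U)_t+q(U)_x\le 0
$$
for \emph{every} $C^2$ entropy pair $(\eta,q)$ with $\eta$ convex on $\{v>0\}$. By a theorem of Wagner~\cite{W}, these solutions correspond one to one to the bounded entropy solutions away from vacuum of the Euler equations in Eulerian coordinates.

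\subsection{Existence and uniqueness}

For bounded data, compensated compactness provides global solutions, possibly with vacuum. See DiPerna~\cite{DP}, Lions, Perthame and Tadmor~\cite{LPT}, Lions, Perthame and Souganidis~\cite{LPS}, and, for $\gamma=1$, Huang and Wang~\cite{HW}. The method gives no information on uniqueness.

Uniqueness is well understood for data of small total variation: see Bressan~\cite{B1}, Bressan and De Lellis~\cite{BDL}, and Chen, Krupa and Vasseur~\cite{CKV}. For data which are small in $L^\infty$ and belong to some $H^s$ with $s>0$, Cheng, Faile and Krupa~\cite{ChFK} proved uniqueness in the Glimm--Lax class.

For large data, the theory is most complete in the isothermal case. Nishida~\cite{N} obtained global solutions for all $BV$ data away from vacuum, and Colombo and Risebro~\cite{CR} proved continuous dependence. Cheng~\cite{Ch} showed that these solutions are unique in a class of entropy solutions which need not be $BV$. Chen, Faile and Krupa~\cite{CFK} extended uniqueness to certain large data of infinite variation.

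\subsection{Non-uniqueness}

In two or more dimensions, solutions satisfying the energy inequality are not unique, by the work of De Lellis and Sz\'ekelyhidi~\cite{DLS} and of Chiodaroli, De Lellis and Kreml~\cite{CDK}. In one dimension it is a long-standing question whether the entropy inequalities single out one bounded solution; see the survey of Bressan~\cite{B2} and the introduction of~\cite{CVY}.

The closest results that we know of in the literature use convex integration. Chen, Vasseur and Yu~\cite{CVY} obtained non-unique continuous solutions for a class of $2\times2$ systems, with no entropy inequality imposed. Krupa~\cite{K} obtained non-uniqueness for systems which lack a strictly convex entropy. The preprint~\cite{X} builds rough solutions of the $p$-system constrained by a single entropy; they do not satisfy the whole family of entropy inequalities.

We show here that the whole family does not give uniqueness, even for the isothermal gas.

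\section{Hyperbolic background}

\subsection{Riemann invariants}

Set
$$
c=v^{-(\gamma+1)/2},\qquad h(v)=\int_v^1 s^{-(\gamma+1)/2}\,ds,\qquad w=u+h,\qquad z=u-h .
$$
For Lipschitz solutions, $(E)$ is equivalent to
\begin{equation}\label{diag}
w_t+c\,w_x=0,\qquad z_t-c\,z_x=0 .
\end{equation}
We regard $c$ as a function of $h=(w-z)/2$. Then $c(0)=1$ and $c'(h)=(\gamma+1)/(2v)$. The function
$$
k(h)\overset{def}{=}\tfrac12\,c'c^{-3/2}=\frac{\gamma+1}{4}\,v^{(3\gamma-1)/4}
$$
will measure the coupling between the two families. It is essential that it is not constant:
\begin{equation}\label{k0}
k_0\overset{def}{=}-\frac{k'(0)}{4}=\frac{(\gamma+1)(3\gamma-1)}{64}>0 .
\end{equation}
The system is invariant under the dilations $(t,x)\mapsto(\Lambda t,\Lambda x)$ and under the reflection $(x,u)\mapsto(-x,-u)$.

\subsection{Shocks}

The following fact is classical (Lax~\cite{L}).

\begin{lemma}\label{shock}
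Suppose that $v<v_e$, $u>u_e$ and
\begin{equation}\label{RH}
(u-u_e)^2=(p(v)-p(v_e))(v_e-v).
\end{equation}
Then the discontinuity with left state $U=(v,u)$, right state $U_e=(v_e,u_e)$ and speed $\lambda=(u-u_e)/(v_e-v)$ is a Lax shock, and it satisfies all convex entropy inequalities.
\end{lemma}

\textsc{Proof:} The Rankine--Hugoniot conditions follow from~(\ref{RH}). Since $-\lambda^2$ is the slope of a chord of the strictly convex function $p$, the speed $\lambda$ lies strictly between the two sound speeds.

Fix $U_e$ and parametrize $U$ and $\lambda$ by $r=v_e-v$. Then $\lambda'(r)>0$. The entropy inequality says that
$$
D(r)=q(U)-q(U_e)-\lambda\,(\eta(U)-\eta(U_e))
$$
is nonnegative. We have $D(0)=0$, and differentiating the Rankine--Hugoniot conditions gives
$$
D'(r)=\lambda'(r)\big[\eta(U_e)-\eta(U)-\nabla\eta(U)\cdot(U_e-U)\big]\ge0 .\qquad\blacksquare
$$

\subsection{Transport between two walls}

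Let $\lambda_\pm$ be $C^1$ functions on $[0,T]\times[0,1]$ with $\frac12\le\pm\lambda_\pm\le2$. A \emph{ray} moves to the right with speed $\lambda_+$ until it meets the wall $x=1$, then to the left with speed $\lambda_-$ until it meets the wall $x=0$, and so on. Its pieces are called \emph{legs}. A leg is \emph{complete} if it joins the two walls.

\begin{lemma}\label{strip}
Let $A,B\ge0$ and $L\ge1$. Let $a,b$ be bounded functions, and let $m(t)=\max(\|a(t)\|_\infty,\|b(t)\|_\infty)$. Assume that
$$
|(\partial_t+\lambda_+\partial_x)a|\le Am(t)+B,\qquad |(\partial_t+\lambda_-\partial_x)b|\le Am(t)+B
$$
along characteristics, and that
$$
|a(t,0)|\le L|b(t,0)|+B,\qquad |b(t,1)|\le L|a(t,1)|+B .
$$
Then, with $n=2T+1$,
$$
m(t)\le L^n\big(m(0)+(T+n)B\big)\exp(L^nAT).
$$
\end{lemma}

\textsc{Proof:} A ray is reflected at most $n$ times. Integrating along rays gives $m(t)\le L^n\big(m(0)+(T+n)B+A\int_0^tm\big)$, and Gronwall's lemma applies. $\blacksquare$

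\section{Main result}

\begin{theorem}\label{main}
Let $\gamma\ge1$ and $0<\kappa<1$. There exists a datum $U_0$ with the following properties.

\medskip

(i) It is smooth on $\mathbb R\setminus\{0\}$, constant near $+\infty$ and near $-\infty$, and satisfies $|U_0'(x)|\le C/|x|$. For some constants $v_*,u_*>0$,
$$
|v_0(x)-v_*|\le\kappa v_*,\qquad |u_0(x)+u_*\operatorname{sgn}x|\le\kappa u_*\qquad(x\neq0).
$$

(ii) The problem $(E)$ has infinitely many entropy solutions on $[0,1]\times\mathbb R$. Each of them contains exactly two discontinuities, which are Lax shocks issuing from the origin. For $t>0$ each is locally Lipschitz on either side of the shocks, up to the shocks, and $\operatorname{TV}(U(t))\le C(1+|\log t|)$.

\medskip

(iii) If $\gamma=1$, all these solutions extend to entropy solutions on $[0,\infty)\times\mathbb R$.
\end{theorem}

Let us compare this with the results quoted in the introduction.

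\begin{itemize}
\item By $(i)$, the derivative of $U_0$ on $\mathbb R\setminus\{0\}$ is in weak $L^1$, and $U_0\in W^{s,p}_{loc}$ whenever $sp<1$. So in the isothermal uniqueness theorem of~\cite{Ch}, the space $BV$ cannot be replaced by $W^{s,1}_{loc}$ for any $s<1$.

\item The solutions in $(ii)$ are $BV$ at positive times, have strong traces, and stay away from vacuum. No admissibility test which accepts Lax shocks and is applied locally at positive times can exclude any of them.

\item If $U$ is any one of them, the translates $U(\cdot+\tau)$ are $BV$ solutions. Their data are uniformly bounded and tend to $U_0$ in $L^1$ as $\tau\to0$, while the translates themselves tend to $U$. Hence the isothermal $BV$ semigroup has no extension to bounded data which is $L^1$-continuous on bounded sets.

\item The datum describes two nearly uniform streams colliding at a large Mach number. The theorem says nothing about data of small oscillation, or about which solution a vanishing viscosity limit selects.
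\end{itemize}

Here is the idea of the proof. The colliding streams enclose a dense slab of gas between two very strong shocks. Such shocks reflect sound almost perfectly, a feature used by Bressan, Chen and Zhang~\cite{BCZ} in their study of $BV$ bounds. By modulating the density of the streams, we can drive prescribed small waves through the slab. We choose these waves so that every other disturbance evolves by an operator with spectral radius larger than one. This effect is absent at first order in the amplitude, and comes from an explicit bilinear term. Repeating the same waves at a geometric sequence of scales gives an unstable, discretely self-similar solution. The other solutions leave it at $t=0$.

The principle that instability of a self-similar solution yields non-uniqueness comes from incompressible flow: see Jia and \v Sver\'ak~\cite{JS}, Vishik~\cite{V}, and Albritton, Bru\'e and Colombo~\cite{ABC}. To deal with the loss of derivatives we use a two-norm inequality in the manner of Lasota and Yorke~\cite{LaY}.

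\section{Sound waves in a slab}\label{linear}

In this section and the next, implicit constants depend only on $\gamma$ and on the number of derivatives taken.

\subsection{Pumps}

Let $J=[-\frac1{10},\frac{11}{10}]$. A \emph{pump} of duration $T$ is a small smooth solution $(W,Z)$ of~(\ref{diag}) on $[0,T]\times J$ which vanishes for $t$ near $0$ and near $T$. No boundary condition is imposed on it. Pumps can be concatenated in time. We write
$$
H=\tfrac12(W-Z),\qquad c_0=c(H),\qquad c_0'=c'(H).
$$
From~(\ref{diag}),
\begin{equation}\label{dc}
\begin{gathered}
\partial_xc_0=\tfrac12c_0'(W_x-Z_x),\\
(\partial_t+c_0\partial_x)c_0=-c_0c_0'Z_x,\qquad(\partial_t-c_0\partial_x)c_0=-c_0c_0'W_x .
\end{gathered}
\end{equation}
We linearize~(\ref{diag}) around the pump on $0\le x\le1$, keeping the pressure at the walls unperturbed:
\begin{equation}\label{lin}
\left\{\begin{array}{l}
a_t+c_0a_x+\frac12c_0'W_x(a-b)=0,\\[2pt]
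b_t-c_0b_x-\frac12c_0'Z_x(a-b)=0,\\[2pt]
a=b\quad\mbox{at $x=0$ and $x=1$.}
\end{array}\right.
\end{equation}
A pair $(a,b)$ of functions on $(0,1)$ is identified with the function $\phi$ on the circle $\mathbb S=\mathbb R/2\mathbb Z$ given by $\phi(x)=a(x)$ and $\phi(-x)=b(x)$. We write $\|\phi\|$ for its $L^\infty$ norm.

The problem~(\ref{lin}) is solved in $L^\infty$ by integration along rays and Picard iteration. The solution is smooth if the datum is smooth on $\mathbb S$, and it depends continuously on the datum for bounded almost everywhere convergence. Let $M$ be the bounded operator on $L^\infty(\mathbb S)$ which maps the datum to the solution at time $T$.

On $\mathbb S=[-1,1]/\!\sim$, the rays are the solutions of
$$
\partial_tY=c_0(t,|Y|),\qquad Y(0,\sigma)=\sigma .
$$
We call $\sigma$ the \emph{label} of the ray, and $Y(T,\cdot)$ the \emph{ray map}. The Jacobian $j=\partial_\sigma Y$ is continuous across reflections. It satisfies $\frac d{dt}j=\pm(\partial_xc_0)j$, with the sign $+$ on right-going legs and $-$ on left-going legs.

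Let $\sigma_\pm(t,x)$ be the labels of the right-going and left-going rays through $(t,x)$, and let $j_\pm=\pm1/\partial_x\sigma_\pm$ be their Jacobians. These functions are smooth on $[0,T]\times[0,1]$. Indeed, if the pump is extended by zero to $t<0$, then $\sigma_\pm$ is obtained by composing smooth travel time maps. In particular the ray map is a smooth diffeomorphism.

\begin{proposition}\label{unstable}
For every small $\eps>0$ there is a pump, of size $O(\eps)$ in $C^1$, whose ray map is the identity and which has the following property. There are a number $\Theta\ge1$ and bounded projections $P$ and $Q=\operatorname{Id}-P$, commuting with $M$, such that
\begin{equation}\label{gap}
\|MP\phi\|\ge4\Theta\|P\phi\|,\qquad\|MQ\phi\|\le\Theta\|Q\phi\|\qquad\mbox{for all $\phi$.}
\end{equation}
Moreover $P\phi_*\ne0$ for some $\phi_*\in C^\infty(\mathbb S)$ which vanishes near the points $0$ and $1$.
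\end{proposition}

The proof occupies the rest of this section.

\subsection{A formula for $M$}

\begin{lemma}\label{formula}
The operator $M$ preserves $\int_{\mathbb S}\phi$. If the ray map is the identity, and $\phi$ is smooth with mean zero, then
\begin{equation}\label{Mformula}
\begin{split}
M\phi(\sigma)-\phi(\sigma)={}&\sum_{\rm right}\partial_\sigma W\int\big(k(H)-k(W/2)\big)c_0\,b\,dt\\
&-\sum_{\rm left}\partial_\sigma Z\int\big(k(H)-k(-Z/2)\big)c_0\,a\,dt .
\end{split}
\end{equation}
The sums run over the complete right-going and left-going legs of the ray $\sigma$, and the integrals are taken along these legs. The factors $\partial_\sigma W=jW_x$ and $\partial_\sigma Z=-jZ_x$ are constant on the respective legs.
\end{lemma}

\textsc{Proof:} By~(\ref{dc}) and~(\ref{lin}), we have $(a+b)_t+(c_0(a-b))_x=0$. This is the linearized conservation of momentum. Thus the form
$$
(a+b)\,dx-c_0(a-b)\,dt
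$$
is closed, and it vanishes along the walls. Its integral over any curve going from the left wall to the right wall therefore equals $\int_{\mathbb S}\phi$. This proves the first assertion.

The form equals $2c_0b\,dt$ on a right-going leg and $-2c_0a\,dt$ on a left-going leg. So if $\phi$ has mean zero,
\begin{equation}\label{null}
\int c_0\,b\,dt=0,\qquad\mbox{respectively}\qquad\int c_0\,a\,dt=0,
\end{equation}
on every complete right-going, respectively left-going, leg.

Next, (\ref{dc}) and~(\ref{lin}) give, on right-going and left-going legs respectively,
\begin{equation}\label{along}
\frac d{dt}\frac{j\,a}{\sqrt{c_0}}=jW_x\,k(H)\,c_0\,b,\qquad\frac d{dt}\frac{j\,b}{\sqrt{c_0}}=jZ_x\,k(H)\,c_0\,a .
\end{equation}
The two differentiated quantities agree at reflections. Their value is $\phi(\sigma)$ at $t=0$ and $M\phi(\sigma)$ at $t=T$.

Since $W$ is constant on each right-going leg, so is its derivative $jW_x$ with respect to the label. This derivative vanishes on legs which reach $t=0$ or $t=T$. The same holds for $Z$ on left-going legs. We now integrate~(\ref{along}), and use~(\ref{null}) to subtract a constant from $k(H)$ on each leg. This gives~(\ref{Mformula}). $\blacksquare$

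\subsection{Simple waves and the ray map}

A stage of a pump during which $Z\equiv0$ contributes nothing to~(\ref{Mformula}), because there $H=W/2$. Such stages do change the ray map.

\begin{lemma}\label{corrector}
Let $g$ be a smooth diffeomorphism of $\mathbb S$ with $g=\operatorname{id}+O(\eps)$ in $C^2$. If $\eps$ is small, then $g$ is the ray map of a pump with $Z\equiv0$ and $W=O(\eps)$ in $C^1$.
\end{lemma}

\textsc{Proof:} Take a fixed cutoff $\psi$, supported in a proper arc and equal to $1$ on a smaller arc, and put $g_1=\operatorname{id}+\psi\,(g-\operatorname{id})$. Both $g_1$ and $g\circ g_1^{-1}$ equal the identity on some arc. Concatenation composes ray maps, so we may assume that $g$ has this property. Then
$$
g(\sigma)=\sigma-e(-\sigma),
$$
where $e$ is smooth and compactly supported in an open interval $I\subset[2,6]$ of length less than $2$. In this formula the argument of $e$ is read modulo $2$.

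On the real line, put $r(\beta)=1+e(\beta)/2$ and consider the straight lines
$$
t=\int_0^\beta r+r(\beta)^2x .
$$
Since $\partial_\beta t=r(1+2r'x)>0$, they foliate $\mathbb R\times J$. On the line $\beta$, let $Z=0$ and let $W$ be the constant for which $c_0=r(\beta)^{-2}$. This defines a solution of~(\ref{diag}) which is $O(\eps)$ in $C^1$ and has compact support in $t>0$.

On a left-going characteristic $dt=-r^2dx$, that is, $d(\beta+2r(\beta)x)=0$. Therefore a ray which leaves the wall $x=0$ on the line $\beta$ leaves it the next time on the line $\beta+2+e(\beta)$.

The ray $\sigma$ starts with $\beta\equiv-\sigma$ modulo $2$. It uses a parameter in $I$ at most once, because $\operatorname{id}+e$ maps $I$ to itself. It thus ends with $\beta\equiv-g(\sigma)$. After the wave has passed, we get $Y(t,\sigma)=g(\sigma)+t-\frac12\int e$. It remains to choose a duration $T\ge8$ with $T\equiv\frac12\int e$ modulo $2$. $\blacksquare$

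\subsection{The second order term}

Fix $f_1,f_2\in C_c^\infty(\frac14,\frac34)$ with $\int f_1f_2'=1$, and set
$$
g_1=f_2(\cdot+1),\qquad g_2=f_1(\cdot+1).
$$
The last two functions are supported in $(-\frac34,-\frac14)$. We also view all four as functions on $\mathbb S$.

For $i=1,2$ and $|t-2i|\le1$, let $(W,Z)$ be the solution of~(\ref{diag}) on the whole line with
$$
W(2i,x)=\eps f_i(x),\qquad Z(2i,x)=\eps g_i(-x).
$$
It is smooth and $O(\eps)$ in every $C^m$. It consists of two wave packets which cross each other, and it vanishes on $J$ when $\frac9{10}\le|t-2i|\le1$. Extending by zero gives a pump on $[0,6]\times J$ whose ray map is $\operatorname{id}+O(\eps)$ in $C^2$. We follow it with the pump that Lemma~\ref{corrector} provides for the inverse of this map. The ray map of the concatenation is the identity.

\begin{lemma}\label{second}
For this pump, and for all $\phi\in L^\infty(\mathbb S)$ of mean zero,
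$$
\|M\phi-\phi-k_0\eps^2\mathcal K\phi\|\lesssim\eps^3\|\phi\|,\qquad\mathcal K\phi\overset{def}{=}\sum_{i=1}^2\Big(f_i'\int_{\mathbb S}g_i\phi+g_i'\int_{\mathbb S}f_i\phi\Big).
$$
\end{lemma}

\textsc{Proof:} By mollification we may take $\phi$ smooth. Only the two crossings contribute to~(\ref{Mformula}). For $t\le6$ we have $Y=\sigma+t+O(\eps)$ and $j=1+O(\eps)$. Lemma~\ref{strip} and~(\ref{along}) then give
$$
a=\phi(\sigma_+)+O(\eps\|\phi\|),\qquad b=\phi(\sigma_-)+O(\eps\|\phi\|).
$$
In the $i$-th crossing, the only leg of the ray $\sigma$ which can contribute is the one containing the time $2i$.

Suppose that this leg is right-going and meets the support of $W$. Along it,
$$
\partial_\sigma W=\eps f_i'(\sigma)+O(\eps^2),\qquad Z=\eps g_i(\sigma_-)+O(\eps^2),
$$
and by~(\ref{k0}),
$$
k(H)-k(W/2)=2k_0Z+O(\eps^2).
$$
The label $\sigma_-$ of the ray being crossed goes exactly once around $\mathbb S$, with $\frac d{dt}\sigma_-=-2+O(\eps)$. Taking $\sigma_-$ as the variable of integration, we find that the leg contributes
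$$
k_0\eps^2f_i'(\sigma)\int_{\mathbb S}g_i\phi+O(\eps^3\|\phi\|).
$$
If the leg is left-going and meets the support of $Z$, then $\partial_\sigma Z=\eps g_i'(\sigma)+O(\eps^2)$ and $k(H)-k(-Z/2)=-2k_0W+O(\eps^2)$. In the same way, it contributes
$$
k_0\eps^2g_i'(\sigma)\int_{\mathbb S}f_i\phi+O(\eps^3\|\phi\|).
$$
For the remaining labels there is no contribution, and $f_i'(\sigma)$ and $g_i'(\sigma)$ are $O(\eps)$. $\blacksquare$

\subsection{Proof of Proposition~\ref{unstable}}

The choice of $f_i$ and $g_i$ gives
$$
\mathcal Kf_2'=g_1',\qquad\mathcal Kg_1'=f_2',\qquad\mathcal Kf_1'=-g_2',\qquad\mathcal Kg_2'=-f_1' .
$$
Hence $\mathcal K^3=\mathcal K$, and $\phi_*=f_2'+g_1'$ satisfies $\mathcal K\phi_*=\phi_*$.

On the (complexified) subspace of functions of mean zero, Lemma~\ref{second} says that $(M-\operatorname{Id})/(k_0\eps^2)$ tends to $\mathcal K$ in operator norm as $\eps\to0$. For small $\eps$, its spectrum therefore lies in the discs of radius $\frac14$ centred at $-1$, $0$ and $1$. The Riesz projection for the last disc converges to that of $\mathcal K$, so it does not annihilate $\phi_*$. On the one-dimensional quotient by this subspace, $M$ acts as the identity.

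It follows that the circle of radius $\theta=1+\frac12k_0\eps^2$ does not meet the spectrum of $M$ on $L^\infty(\mathbb S)$. Let $P$ be the Riesz projection for the part of the spectrum outside this circle. It preserves real functions, and $P\phi_*\neq0$. By the spectral radius formula, for $n$ large,
$$
\|M^nP\phi\|\ge4\theta^n\|P\phi\|,\qquad\|M^nQ\phi\|\le\theta^n\|Q\phi\| .
$$
Repeating the pump $n$ times replaces $M$ by $M^n$. It changes neither the $C^1$ norm nor the ray map. $\blacksquare$

\section{Proof of $(i)$ in Theorem~\ref{main}}\label{background}

We fix $\eps$ small in terms of $\gamma$ and $\kappa$, and take the pump of Proposition~\ref{unstable}. Let $T$ be its duration. A second parameter $\delta>0$ will be chosen last, small in terms of the pump. In particular $\delta T$ is small.

We shall build a discretely self-similar solution $\bar U$ which equals the pump between two shocks. We describe the shock on the right and the flow beyond it. The left side is treated in the same way, after the reflection $(x,u)\mapsto(-x,-u)$.

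\subsection{Strong shocks}

For a small parameter $\delta_+$ and for $V$ near $\gamma$, consider the outer states
\begin{equation}\label{outer}
U_e(V)=\big(\delta_+^{-2}V,\;-\delta_+^{-1}+\delta_+^{\gamma-1}h(V)\big).
\end{equation}
Since $h(\delta_+^{-2}V)=h(\delta_+^{-2})+\delta_+^{\gamma-1}h(V)$, they all have the same invariant $z$. Their sound speed is $\delta_+^{\gamma+1}V^{-(\gamma+1)/2}$.

For an inner state $(v,u)$ near $(1,0)$, the relation~(\ref{RH}) becomes
\begin{equation}\label{RH2}
\big(1+\delta_+u-\delta_+^\gamma h(V)\big)^2=\big(p(v)-\delta_+^{2\gamma}p(V)\big)\big(V-\delta_+^2v\big).
\end{equation}
The other hypotheses of Lemma~\ref{shock} hold automatically, and the shock speed is $\delta_+\Sigma$, where
$$
\Sigma=\frac{1+\delta_+u-\delta_+^\gamma h(V)}{V-\delta_+^2v}=\frac1V+O(\delta_+).
$$
For $\delta_+=0$, equation~(\ref{RH2}) reads $Vp(v)=1$. By the implicit function theorem, in a fixed neighbourhood of $(w,z,V)=(0,0,\gamma)$ it is equivalent to each of the relations
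\begin{equation}\label{IFT}
\begin{gathered}
V=\mathcal V(w,z)=\frac1{p(v)}+O(\delta_+),\\
z=\mathcal Z(w,V)=w-2h\big(p^{-1}(1/V)\big)+O(\delta_+).
\end{gathered}
\end{equation}
All the remainders here are $O(\delta_+)$ in every $C^m$.

\subsection{The flow between the shocks}

Translate the pump so that its walls are at $x=\pm\frac12$. Solve
$$
\dot s_+=\delta_+\Sigma,\qquad s_+(0)=\tfrac12,
$$
where the inner state is the value of the pump at $(t,s_+(t))$, and $V=\mathcal V$. Then
$$
s_+(T)=\tfrac12+\delta_+T\big(\gamma^{-1}+O(\eps+\delta_+)\big).
$$
On the left we get a curve $x=-s_-(t)$ depending on a parameter $\delta_-$. By the intermediate value theorem, we can choose
\begin{equation}\label{deltas}
\delta_\pm=\delta\,(1+O(\eps+\delta))
\end{equation}
so that $s_\pm(T)=\frac12+\delta T/\gamma$. Put
$$
\Lambda=1+\frac{2\delta T}\gamma,\qquad t_0=\frac\gamma{2\delta}.
$$
Then $\Lambda t_0=t_0+T$ and $s_\pm(T)=\Lambda s_\pm(0)$.

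We move the whole picture to the time interval $[t_0,\Lambda t_0]$, and extend it to all $t>0$ by
$$
\bar s_\pm(\Lambda t)=\Lambda\bar s_\pm(t),\qquad\bar U(\Lambda t,\Lambda x)=\bar U(t,x).
$$
Near the times $\Lambda^nt_0$, $n\in\mathbb Z$, the inner state is $(1,0)$ and the speeds are constant. So the curves are smooth, and $\bar U$ is a smooth solution in the region $-\bar s_-(t)\le x\le\bar s_+(t)$, $t>0$.

\subsection{The flow outside the shocks}

Let $\bar V(\tau)$ be the value of $\mathcal V$ on the right shock at time $\tau$. It satisfies $\bar V(\Lambda\tau)=\bar V(\tau)$, and $\bar V'=O(\eps)$ on $[t_0,\Lambda t_0]$. Hence, for all $\tau>0$,
\begin{equation}\label{Vbar}
\bar V(\tau)=\gamma+O(\eps+\delta),\qquad\tau|\bar V'(\tau)|\lesssim\eps/\delta .
\end{equation}
Let $\omega(\tau)=\delta_+^{\gamma+1}\bar V(\tau)^{-(\gamma+1)/2}$. We assign the state $U_e(\bar V(\tau))$ to the segment
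$$
x=\chi(\tau,t)\overset{def}{=}\bar s_+(\tau)+\omega(\tau)(t-\tau),\qquad0\le t\le2\tau .
$$
By~(\ref{Vbar}),
\begin{equation}\label{chi}
\partial_\tau\chi=\bar s_+'(\tau)-\omega(\tau)+\omega'(\tau)(t-\tau)=\delta_+\big(\gamma^{-1}+O(\eps+\delta+\delta^{\gamma-1}\eps)\big).
\end{equation}
This is at least $\delta_+/(2\gamma)$ when $\eps$ and $\delta$ are small, including in the case $\gamma=1$.

So the segments do not cross. They fill the region $x\ge\chi(t/2,t)$, $t>0$, which contains a neighbourhood of the right shock. Each of them is a characteristic for $w$, and $z$ is constant, so we have defined a smooth solution of~(\ref{diag}). We call it the \emph{outer flow}. By Lemma~\ref{shock}, the inner flow and the two outer flows together form an entropy solution $\bar U$ for $t>0$.

\subsection{The datum}

The map $\tau\mapsto\chi(\tau,0)$ has positive derivative and commutes with multiplication by $\Lambda$. It is therefore a diffeomorphism of $(0,\infty)$. The trace of the outer flows at $t=0$ is thus smooth on $\mathbb R\setminus\{0\}$ and invariant under $x\mapsto\Lambda x$. In particular its derivative is bounded by $C/|x|$.

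Each outer flow is constant near its segment $\tau=\Lambda t_0$. Beyond this segment we may replace it by that constant. This does not affect anything near the shocks up to time $t_0$. We let $U_0$ be the trace at $t=0$ of these truncated outer flows. By~(\ref{outer}), (\ref{deltas}) and~(\ref{Vbar}), it satisfies $(i)$ with $v_*=\gamma\delta^{-2}$ and $u_*=\delta^{-1}$.

We shall prove $(ii)$ on the interval $[0,t_0]$. A final dilation, which preserves $(i)$, makes $t_0=1$.

\section{Proof of $(ii)$ in Theorem~\ref{main}}

In this section, constants may depend on the pump. They do not depend on $\delta$ until $\delta$ is fixed in Subsection~\ref{conesec}.

\subsection{Reduction to a return map}

We look for other solutions with the same outer flows as $\bar U$, but with different shocks $x=\pm s_\pm(t)$ and a different inner flow. Consider first the period $t_0\le t\le t_0+T$, and regard the pump as defined on this interval.

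We locate the right shock by the parameter $\tau=t+\xi_+(t)$ of the outer segment that it meets at time $t$. Thus $s_+=\chi(t+\xi_+,t)$. The jump conditions are
$$
z=\mathcal Z(w,\bar V(\tau)),\qquad\dot s_+=\delta_+\Sigma,
$$
and the second one is equivalent to
$$
\dot\xi_+=\frac{\delta_+\Sigma-\omega(\tau)}{\partial_\tau\chi(\tau,t)}-1 .
$$
For $|\xi_+|\le1$, the numerator and the denominator both equal $\delta_+\big(1/\bar V(\tau)+O(\delta)\big)$, in every $C^m$. So the right-hand side is $O(\delta)$. We define $\xi_-$ in the same way on the left.

Change variables by $x=-s_-+y(s_++s_-)$, with $0\le y\le1$. Write
$$
\xi=(\xi_-,\xi_+),\qquad\zeta(t)=\big(\xi(t),z(t,0),w(t,1)\big).
$$
The quantities $s_\pm-\frac12$ and $\dot s_\pm$ are smooth functions of $(t,\zeta)$ of size $O(\delta)$. The characteristic speeds become
$$
\lambda_\pm=\frac{\pm c(h)-y\dot s_++(1-y)\dot s_-}{s_++s_-}=\pm c(h)+\mu_\pm(t,y,w,z,\zeta).
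$$
Using~(\ref{IFT}), the free boundary problem takes the form
\begin{equation}\label{S}
\left\{\begin{array}{ll}
w_t+\lambda_+w_y=0,\qquad z_t+\lambda_-z_y=0,&\dot\xi=R(t,\zeta),\\[2pt]
w=z+2H(t+\xi_-,0)+\nu_-(t,\xi_-,z)&\mbox{at $y=0$,}\\[2pt]
z=w-2H(t+\xi_+,1)+\nu_+(t,\xi_+,w)&\mbox{at $y=1$.}
\end{array}\right.
\end{equation}
Here $H$ is extended by zero slightly beyond the period. The functions $\mu_\pm$, $\nu_\pm$ and $R$ are smooth, and $O(\delta)$ in $C^2$, for $(w,z,\zeta)$ in a fixed neighbourhood of the values corresponding to the pump.

The flow $\bar U$ gives a solution $(\bar w,\bar z,0)$ of~(\ref{S}), and $(\bar w,\bar z)=(W,Z)+O(\delta)$ in $C^2$. We describe another solution by its \emph{state} $(\phi,\xi)$, where
$$
\phi=(a,b)=(w-\bar w,z-\bar z)\in C^1([0,1])^2 .
$$
As before, $\phi$ is also viewed as an element of $L^\infty(\mathbb S)$. We set
$$
[\phi]=\max(\|a_y\|_\infty,\|b_y\|_\infty),\qquad N_0=\|\phi\|+|\xi|,\qquad N=N_0+[\phi].
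$$
A state at time $t_0$ is \emph{compatible} if it satisfies the two boundary conditions and their first time derivatives, the latter being computed from the equations.

We use the classical local theory of free boundary problems (Li and Yu~\cite{LY}) in the following form. Suppose that the boundaries are non-characteristic, and that on each of them the speed and the incoming Riemann invariant are smooth functions of time, position and the outgoing invariant. Then compatible $C^1$ data give a unique local $C^1$ solution. It continues as long as it stays in a compact subset of the region where these hypotheses hold and its $C^1$ norm stays bounded.

\subsection{Estimates over one period}

\begin{proposition}\label{period}
There exist $C\ge1$ and $d_0>0$ with the following property. Let $(\phi,\xi)$ be a compatible state at time $t_0$ with $\delta+N\le d\le d_0$. Then~(\ref{S}) has a $C^1$ solution on $[t_0,t_0+T]$, along which $N(t)\le CN$. Its final state $(\phi^1,\xi^1)$ satisfies
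\begin{align}
|\xi^1-\xi|&\le CdN,\label{e1}\\
[\phi^1]&\le[\phi]+CN_0+CdN,\label{e2}\\
\|\phi^1-M\phi\|&\le C|\xi|+CdN.\label{e3}
\end{align}
\end{proposition}

\textsc{Proof:} We work on an interval of existence on which $N^*=\sup N(t)\le\sqrt d$, and put $d^*=\delta+N^*$. Let $D_\pm=\partial_t+\lambda_\pm\partial_y$, and let $\bar\lambda_\pm$ be the speeds of $(\bar w,\bar z,0)$. Then
\begin{equation}\label{diff}
D_+a=-(\lambda_+-\bar\lambda_+)\bar w_y,\qquad D_-b=-(\lambda_--\bar\lambda_-)\bar z_y .
\end{equation}
By Taylor's formula, $\lambda_\pm\mp c_0$ and its $y$-derivative are $O(d^*)$, and
\begin{equation}\label{taylor}
\begin{split}
\lambda_\pm-\bar\lambda_\pm&=\pm\tfrac12c_0'(a-b)+O(d^*N_0(t)),\\
\partial_y(\lambda_\pm-\bar\lambda_\pm)&=\pm\tfrac12c_0'(a_y-b_y)+O(N_0(t)+d^*N^*).
\end{split}
\end{equation}
Subtracting the other equations of~(\ref{S}) for the two solutions gives $|\dot\xi|\lesssim\delta N_0(t)$, and
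\begin{equation}\label{walls}
|a-b|\lesssim|\xi(t)|+\delta|b|\ \mbox{ at $y=0$,}\qquad|a-b|\lesssim|\xi(t)|+\delta|a|\ \mbox{ at $y=1$.}
\end{equation}

\medskip

\emph{Step 1: the uniform norm.} Lemma~\ref{strip}, with $L=2$, gives
$$
\|\phi(t)\|\lesssim\|\phi\|+\sup|\xi(t)|.
$$
Moreover $|\xi(t)-\xi|\lesssim\delta\sup N_0(t)$. For small $\delta$ it follows that $N_0(t)\lesssim N_0$ and $|\xi(t)-\xi|\lesssim\delta N_0$.

\medskip

\emph{Step 2: the derivatives.} Let $G=N_0+d^*N^*$. Differentiating~(\ref{diff}) and using~(\ref{taylor}), we get
\begin{align*}
D_+a_y&=-\big(\partial_yc_0+\tfrac12c_0'W_y\big)a_y+\tfrac12c_0'W_y\,b_y+O(G),\\
D_-b_y&=\big(\partial_yc_0-\tfrac12c_0'Z_y\big)b_y+\tfrac12c_0'Z_y\,a_y+O(G).
\end{align*}
As usual for $C^1$ solutions, these identities hold in integrated form along characteristics.

The off-diagonal terms are derivatives along the characteristics up to errors $O(G)$, because~(\ref{diff}) gives
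$$
D_+b=2c_0b_y+O(G),\qquad D_-a=-2c_0a_y+O(G).
$$
The diagonal terms are removed by the smooth weights $E_\pm=j_\pm^2/\sqrt{c_0}$. Indeed, by~(\ref{dc}),
\begin{align*}
(\partial_t+c_0\partial_y)\log E_+&=\partial_yc_0+\tfrac12c_0'W_y,\\
(\partial_t-c_0\partial_y)\log E_-&=-\partial_yc_0+\tfrac12c_0'Z_y .
\end{align*}
Consequently the functions
$$
\tilde a=E_+\Big(a_y-\frac{c_0'W_y}{4c_0}\,b\Big),\qquad\tilde b=E_-\Big(b_y+\frac{c_0'Z_y}{4c_0}\,a\Big)
$$
satisfy $D_+\tilde a=O(G)$ and $D_-\tilde b=O(G)$.

Now differentiate the boundary conditions of~(\ref{S}) in time for both solutions, and subtract. This gives $a_t-b_t=O(G)$ at the walls. By~(\ref{diff}), $a_t=-c_0a_y+O(G)$ and $b_t=c_0b_y+O(G)$. Since $E_+=E_-$ at the walls, we find $\tilde a+\tilde b=O(G)$ there.

At both ends of the period, the pump vanishes and $j_\pm=1$. At the final time this uses that the ray map is the identity. So $(\tilde a,\tilde b)=(a_y,b_y)$ at both ends. Lemma~\ref{strip}, with $A=0$ and $L=1$, now gives
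\begin{equation}\label{LYineq}
\max\big(\|\tilde a(t)\|_\infty,\|\tilde b(t)\|_\infty\big)\le[\phi]+O(G).
\end{equation}
Together with Step 1, this yields $N^*\lesssim N+d^*N^*$. If $d_0$ is small, it follows that $N^*\le CN<\sqrt d$. By continuation, the solution exists on the whole period, and $d^*\lesssim d$. Then~(\ref{e1}) follows from Step 1, and~(\ref{e2}) from~(\ref{LYineq}).

\medskip

\emph{Step 3: comparison with the linear problem.} By~(\ref{diff}) and~(\ref{taylor}), the pair $(a,b)$ satisfies the two equations of~(\ref{lin}) up to errors $O(dN)$. By~(\ref{walls}) and Step 1, it satisfies the boundary conditions of~(\ref{lin}) up to errors $O(|\xi|+dN)$. We apply Lemma~\ref{strip} to the difference between $(a,b)$ and the solution of~(\ref{lin}) with datum $\phi$. This gives~(\ref{e3}). $\blacksquare$

\medskip

The dilation by $\Lambda^{-1}$ preserves $\bar U$, and brings the time $t_0+T$ back to $t_0$. It turns the final state into the compatible state
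$$
F(\phi,\xi)\overset{def}{=}(\phi^1,\xi^1/\Lambda).
$$
An orbit of $F$ thus describes a solution over consecutive periods.

\subsection{An invariant cone}\label{conesec}

Let $C$ be the constant of Proposition~\ref{period}, and let $\Pi=\|P\|+\|Q\|\ge1$. Set
$$
K_1=1+\frac{\|Q\phi_*\|}{\|P\phi_*\|},\qquad K_2=C(K_1+2)+\frac{[\phi_*]}{\|P\phi_*\|},\qquad K_3=\frac1{2C\Pi},
$$
and $K=K_1+K_2+2$. For a state $(\phi,\xi)$, write $r=\|P\phi\|$. Let $\mathcal C$ be the set of compatible states such that
$$
\|Q\phi\|\le K_1r,\qquad[\phi]\le K_2r,\qquad|\xi|\le K_3r .
$$
In $\mathcal C$ we have $N_0\le(K_1+2)r$ and $N\le Kr$.

Choose $d\le d_0$ with $CdK\le K_3/(2\Pi)$. We now fix $\delta\le d/2$, small enough for all the preceding arguments, and we put $r_0=d/(2K)$.

\begin{lemma}\label{cone}
There is a constant $C_1$ with the following property. If $(\phi,\xi)\in\mathcal C$ and $r\le r_0$, then $F(\phi,\xi)\in\mathcal C$, and $r^1=\|P\phi^1\|$ satisfies $3r\le r^1\le C_1r$.
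\end{lemma}

\textsc{Proof:} Proposition~\ref{period} applies, and $CdN\le K_3r/(2\Pi)$. By~(\ref{e3}),
$$
\|\phi^1-M\phi\|\le r/\Pi .
$$
Hence $r^1\le(\|M\|+1)r$. By~(\ref{gap}),
$$
r^1\ge(4\Theta-1)r\ge3\Theta r,\qquad\|Q\phi^1\|\le(\Theta K_1+1)r\le K_1r^1 .
$$
Finally, (\ref{e2}) and~(\ref{e1}) give
$$
[\phi^1]\le\big(K_2+C(K_1+2)+1\big)r\le K_2r^1,\qquad|\xi^1|\le2K_3r\le K_3r^1 .\qquad\blacksquare
$$

\subsection{Passing to the limit}

Fix $r_*\in(0,r_0]$. For small $\alpha>0$, the state $(\alpha\phi_*,0)$ belongs to $\mathcal C$. It is compatible because $\phi_*$ vanishes near the walls.

Iterate $F$ from this state, and let $n$ be the last step at which $r\le r_*$. By Lemma~\ref{cone}, the number $n$ is finite, and it tends to infinity as $\alpha\to0$. Moreover $r\ge r_*/C_1$ at step $n$.

After a dilation, this orbit is a solution on $[\Lambda^{-n}t_0,t_0]$. It has the same outer flows as $\bar U$, and its state at time $t_0$ satisfies
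\begin{equation}\label{size}
r_*/C_1\le\|P\phi(t_0)\|\le r_* .
\end{equation}
On each of its periods, dilated to $[t_0,\Lambda t_0]$, we have $N(t)\le CKr_*$. Therefore $w$, $z$ and $\xi$ are Lipschitz in $(t,y)$ on every compact time interval in $(0,t_0]$, uniformly in $\alpha$.

By the Arzel\`a--Ascoli theorem, they converge locally uniformly along some sequence $\alpha\to0$. So do $s_\pm$ and $\dot s_\pm$, which are continuous functions of $(t,\zeta)$. The limit is a locally Lipschitz solution between two $C^1$ curves. Across these curves, it is joined to the outer flows by the shocks of Lemma~\ref{shock} and their reflections. Lipschitz solutions satisfy the entropy conditions with equality. With the truncated outer flows, we thus obtain a weak solution $U$ on $(0,t_0]\times\mathbb R$ which satisfies all convex entropy inequalities.

The values of $U$ lie in a fixed compact subset of $\{v>0\}$. We have $0<s_\pm(t)\lesssim t$, and $U$ equals the outer flows beyond the shocks. So $U(t)\to U_0$ in $L^1$ as $t\to0$, and $U$ is an entropy solution of $(E)$.

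At time $t$, the inner flow has Lipschitz constant $O(1/t)$ on an interval of length $O(t)$. By~(\ref{Vbar}), the outer flows have variation $O(1+\log(t_0/t))$. This gives the bound on $\operatorname{TV}(U(t))$.

Finally, (\ref{size}) passes to the limit, because $P$ is bounded on $L^\infty$. The function $U(t_0)$ determines the positions of the two shocks, and hence $\phi(t_0)$. The choices
$$
r_*=r_0(2C_1)^{-i},\qquad i=0,1,2,\dots
$$
make the intervals in~(\ref{size}) disjoint. They therefore give pairwise different solutions with the same datum. $\blacksquare$

\section{Proof of $(iii)$ in Theorem~\ref{main}}

Let $\gamma=1$. Nishida's theorem~\cite{N} states that, for a datum of bounded variation with $\inf v>0$, Glimm's scheme yields a global weak solution for which $(\log v,u)$ is bounded and has variation bounded uniformly in time. Solutions obtained by this scheme are continuous in time with values in $L^1_{loc}$, and satisfy the convex entropy inequalities~\cite{L}.

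By $(ii)$, this applies to the datum $U(1)$ for each of the solutions constructed above. Joining the two pieces at $t=1$ gives a global entropy solution. $\blacksquare$

\end{document}
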